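# Wiener's Tauberian theorem holds for all amenable discrete groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an amenable discrete group with a 2-cocycle $c$. For every representation $\pi$ of $\ell^1(G,c)$ on a Banach space we construct a $*$-representation $\sigma$ such that $\operatorname{sp}\sigma(f)\subseteq\operatorname{sp}\pi(f)$ for all self-adjoint $f$. It follows that every amenable discrete group has the Wiener property. We also prove that Wiener's lemma holds for finitely supported functions on a discrete group if and only if the group has subexponential growth, and we recover the growth rate from $\ell^p$-spectral radii. Finally, we give a non-amenable Wiener group.

## 1. Introduction

Groups are discrete unless stated otherwise, and ideals are two-sided. For a normalized 2-cocycle $c:G\times G\to\mathbb T$, the Banach $*$-algebra $\ell^1(G,c)$ is defined by $\delta_g\delta_h=c(g,h)\delta_{gh}$ and $\delta_g^*=\delta_g^{-1}$. Its enveloping $C^*$-algebra is $C^*(G,c)$. A *Banach representation* is a continuous unital homomorphism $\pi:\ell^1(G,c)\to B(X)$, where $X\neq0$ is a complex Banach space. For $c=1$, we write $\lambda_p(f)$ for left convolution by $f$ on $\ell^p(G)$, and $r_p(f)$ for its spectral radius.

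Wiener's theorem on functions with nonvanishing Fourier transform has two noncommutative forms.

* *Wiener's lemma*, or spectral invariance: if $f\in\ell^1(G)$ is invertible on $\ell^2(G)$, then it is invertible in $\ell^1(G)$.
* *Wiener's Tauberian theorem*: every proper closed ideal of $\ell^1(G)$ is annihilated by an irreducible $*$-representation. Groups with this property are called *Wiener groups*.

Austad [1] proved spectral invariance for twisted convolution algebras whose Mackey group is symmetric and $C^*$-unique. Symmetry is very restrictive. Omland [14] recently showed that $\ell^1(G)$ is symmetric exactly when $G$ is FC-hypercentral, which for finitely generated groups means virtually nilpotent. We show that two substantial parts of Wiener's theory extend far beyond this class.

### The Tauberian theorem

The Wiener property has been studied since Leptin's work in the 1970s. It is known for semidirect products of abelian groups [9], nilpotent groups [12], and compactly generated groups of polynomial growth [11]. For discrete groups of subexponential growth it follows easily from Hulanicki's spectral radius estimate [7]. See [5] for the current picture. To my knowledge it was not known even for all solvable discrete groups.

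**Theorem A.** *Let $G$ be amenable, and let $\pi$ be a Banach representation of $\ell^1(G,c)$. There are a unital $C^*$-algebra $M$ with a faithful tracial state and a unital $*$-homomorphism $\sigma:\ell^1(G,c)\to M$ such that*
$$\operatorname{sp}\sigma(f)\subseteq\operatorname{sp}\pi(f)\qquad\text{for all } f=f^*\in\ell^1(G,c).$$
*In particular, $\ker\pi\subseteq\ker\sigma$.*

**Corollary B.** *Every amenable discrete group is a Wiener group. More generally, for amenable $G$ and every $c$:*

1. *Every proper ideal of $\ell^1(G,c)$ is annihilated by an irreducible $*$-representation. Thus, if no irreducible $*$-representation annihilates $f$, then $\sum_{i=1}^k a_ifb_i=1$ for some $a_i,b_i\in\ell^1(G,c)$.*
2. *Every maximal ideal of $\ell^1(G,c)$ is closed under the involution.*
3. *If $C^*(G,c)$ is simple, then $\ell^1(G,c)$ is simple.*

**Corollary C.** *A group $G$ is amenable if and only if every $f\in\ell^1(G)$ that is invertible on $\ell^2(G)$ generates $\ell^1(G)$ as an ideal.*

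The Wiener property itself does not imply amenability. Carter and White [5] note that no non-amenable Wiener group was known, and we give one in Section 6.

### Wiener's lemma for finitely supported functions

For a finite symmetric set $S\ni e$, put $\gamma(S)=\lim_n|S^n|^{1/n}=\inf_n|S^n|^{1/n}$. The group has *subexponential growth* if $\gamma(S)=1$ for all such $S$. It is *quasi-Hermitian* if every finitely supported $f=f^*$ has real spectrum in $\ell^1(G)$.

Groups of subexponential growth are quasi-Hermitian [7, 17]. In the other direction, Jenkins [8] excluded free subsemigroups, and Palma [15] excluded sufficiently fast growth for Hermitian groups. Samei and Wiersma [17] proved that quasi-Hermitian groups are amenable, and obtained subexponential growth for those that are elementary amenable. Omland's construction does not apply here, since it produces elements of infinite support. We prove the full converse, for every exponent.

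**Theorem D.** *Let $G$ be a group, and let $1\le p\le\infty$ with $p\ne2$. The following are equivalent.*

* (a) *$G$ has subexponential growth.*
* (b) *Every finitely supported $f$ that is invertible on $\ell^2(G)$ is invertible on $\ell^p(G)$.*
* (c) *Every finitely supported $f=f^*$ has real spectrum on $\ell^p(G)$.*

*Moreover, for finite symmetric $S\ni e$ and $1\le q\le2$, set*
$$M_q(n)=\sup\{r_q(f): f=f^*,\ \operatorname{supp}f\subseteq S^n,\ \|\lambda_2(f)\|\le1\}.$$
*Then*
$$\lim_{n\to\infty}M_q(n)^{1/n}=\gamma(S)^{1/q-1/2}.\tag{1}$$

For $p=1$, this says that a discrete group is quasi-Hermitian exactly when it has subexponential growth. For other $p$, it settles the discrete case of the question about $p$-pseudofunctions at the end of [17].

For finitely generated groups we now have three characterizations.

| If $f$ is invertible on $\ell^2(G)$, then | This holds if and only if $G$ is |
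|---|---|
| $f$ is invertible in $\ell^1(G)$, for all $f\in\ell^1(G)$ | virtually nilpotent [14, 17] |
| $f$ is invertible in $\ell^1(G)$, for all finitely supported $f$ | of subexponential growth (Theorem D) |
| $f$ generates $\ell^1(G)$ as an ideal, for all $f\in\ell^1(G)$ | amenable (Corollary C) |

Discreteness is essential. There is a solvable Lie group that is not Wiener [10], and the $ax+b$ group is symmetric despite having exponential growth (see [17]).

### Method

To prove Theorem A we must produce a Hilbert space from an arbitrary Banach space. We first pass to an almost invariant subspace of finite dimension $n$. Its norm may be at distance $\sqrt n$ from every Euclidean norm. However, in Pisier's regular $M$-position, *most* singular values of a contraction are bounded independently of $n$. The group therefore has a uniformly bounded approximate orbit in the nonpositively curved space of inner products. A Følner barycenter of this orbit is an almost invariant inner product. This last step follows the familiar fixed-point approach to unitarization; compare [13].

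For Theorem D we use convolution operators with random phases. A matrix factorization makes their $\ell^2$-operator norms small. The fact that integer polynomials have Mahler measure at least one keeps their $\ell^q$-spectral radii large.

## 2. Almost invariant subspaces

Let $\pi$ be a linear representation of $G$ on a vector space $X\ne0$. For a subspace $V\subseteq X$, put
$$V_g=V\cap\pi(g)^{-1}V.$$
The following lemma is a recent theorem of Bartholdi [2], confirming an assertion of Gromov. We include a short proof of Harder–Narasimhan type.

**Lemma 1.** *Suppose $G$ is amenable, $S\subseteq G$ is finite, and $\varepsilon>0$. There is a nonzero finite-dimensional subspace $V\subseteq X$ with $\dim(V/V_g)\le\varepsilon\dim V$ for all $g\in S$.*

*Proof.* Assume $e\in S$, and fix $x\neq0$ in $X$. For finite $F\subseteq G$, $s>0$, and finite-dimensional $V\subseteq X$, put
$$h_{F,s}(V)=\#\{g\in F:\pi(g)x\in V\}-s\dim V.$$
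To maximize this function it suffices to consider the finitely many subspaces spanned by subsets of $\pi(F)x$. Let $\Psi_F(s)$ be the maximum. We have
$$h_{F,s}(V+W)+h_{F,s}(V\cap W)\ge h_{F,s}(V)+h_{F,s}(W).$$
Suppose $F\subseteq F'$, and let $V$ and $V'$ maximize $h_{F,s}$ and $h_{F',s}$ respectively. Then
$$
\begin{aligned}
h_{F',s}(V+V')-h_{F',s}(V')&\ge h_{F,s}(V+V')-h_{F,s}(V')\\
&\ge h_{F,s}(V)-h_{F,s}(V\cap V')\ge0.
\end{aligned}
$$
So $V+V'$ also maximizes $h_{F',s}$. Taking $F'=F$ shows that there is a largest maximizer $V(F,s)$. The general case shows that $V(F,s)\subseteq V(F',s)$. Clearly $V(gF,s)=\pi(g)V(F,s)$.

The function $\Psi_F$ is continuous and piecewise affine. It satisfies $\Psi_F(0+)=|F|$ and $\Psi_F(s)=0$ for $s\ge|F|$. Its derivative, where it exists, is $-\dim V(F,s)$. Hence
$$\int_0^\infty\dim V(F,s)\,ds=|F|.$$
By Følner's criterion, choose $F$ with $|SF|<(1+\varepsilon)|F|$. Then for some $s$,
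$$\dim V(SF,s)<(1+\varepsilon)\dim V(F,s).$$
The space $V=V(F,s)$ is nonzero, and $V+\pi(g)V\subseteq V(SF,s)$ for $g\in S$. Since $\dim(V/V_g)=\dim(V+\pi(g)V)-\dim V$, the lemma follows. ∎

## 3. Finite-dimensional geometry

Let $V$ be a complex Hilbert space of dimension $n$, with norm $|\cdot|$. For a linear map $T$ from a subspace of $V$ into $V$, with singular values $s_i(T)$, put
$$\nu(T,t)=\tfrac1n\,\#\{i:s_i(T)>t\}.$$
By the min–max principle, $n\nu(T,t)$ is the least codimension, in the domain of $T$, of a subspace on which $|Tx|\le t|x|$. Intersecting such subspaces gives, for operators on $V$,
$$\nu(A+B,s+t)\le\nu(A,s)+\nu(B,t),\qquad \nu(AB,st)\le\nu(A,s)+\nu(B,t).\tag{2}$$

We use the following refinement of Milman's $M$-ellipsoid theorem.

**Theorem (Pisier [16, Chapter 7]).** *There is an absolute constant $C_0$ with the following property. For every origin-symmetric convex body $K\subseteq\mathbb R^N$ there is a centered ellipsoid $D_0$ such that, for every $s\ge1$, the body $K$ is covered by at most $\exp(C_0N/s)$ translates of $sD_0$, and $D_0$ is covered by at most $\exp(C_0N/s)$ translates of $sK$.*

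This is the case $\alpha=1$ of the $\alpha$-regular $M$-position. It is also stated in [6, (1.14)].

**Lemma 2.** *There is an absolute constant $C_1$ such that every nonzero finite-dimensional complex normed space $(V,\|\cdot\|)$ has an inner product with the following property. If $W\subseteq V$ is a subspace and $T:W\to V$ is linear with $\|Tx\|\le\|x\|$, then*
$$\nu(T,t)\le C_1t^{-1/2}\qquad(t\ge1).$$

*Proof.* Let $n=\dim_{\mathbb C}V$, and let $K$ be the unit ball of $V$. Apply Pisier's theorem with $N=2n$, and let $|\cdot|_0$ be the real Euclidean norm with unit ball $D_0$. The Euclidean norm defined by
$$|x|^2=|x|_0^2+|ix|_0^2$$
is invariant under multiplication by $i$, so it comes from a complex inner product. Let $D\subseteq D_0$ be its unit ball.

Fix $s\ge1$ and put $Q=\exp(2C_0n/s)$. Then $D$ is covered by at most $Q$ translates of $sK$. Since $iK=K$, the body $K$ is covered by at most $Q$ translates of $sD_0$, and also by at most $Q$ translates of $isD_0$. The intersection of one translate of each kind has $|\cdot|$-diameter at most $2\sqrt2\,s$. Thus $K$ is covered by at most $Q^2$ translates of $3sD$.

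Let $E\subseteq W$ be spanned by the singular vectors of $T$ with singular values greater than $t$, and put $k=\dim_{\mathbb C}E$. Then
$$tD\cap TE\subseteq T(D\cap E).$$
The set $D\cap E$ is a union of at most $Q$ sets of $\|\cdot\|$-diameter at most $2s$. The image under $T$ of each of them lies in a translate of $2sK$. Hence $tD\cap TE$ is covered by at most $Q^3$ translates of $6s^2D$. Projecting orthogonally onto $TE$ and comparing volumes, we obtain
$$\Bigl(\frac{t}{6s^2}\Bigr)^{2k}\le\exp(6C_0n/s).$$
For $t\ge12$, take $s=\sqrt{t/12}$. This gives $k/n\le3C_0/(s\log2)$, as required. The range $1\le t<12$ is covered by taking $C_1\ge\sqrt{12}$. ∎

We also need the geometry of the space $\mathcal P$ of positive definite operators on $V$. Equip it with the metric
$$d(A,B)=\Bigl(\tfrac1n\operatorname{Tr}\log^2(A^{-1/2}BA^{-1/2})\Bigr)^{1/2}.$$
The following facts are standard [3, Chapter 6]. Closed balls are compact. The group $GL(V)$ acts isometrically by $T\cdot A=TAT^*$, and
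$$d(I,T\cdot I)^2=\frac4n\sum_i\log^2s_i(T).\tag{3}$$
Any $A,B\in\mathcal P$ have a midpoint $A\#B$, which satisfies
$$d(A\#B,Y)^2\le\tfrac12d(A,Y)^2+\tfrac12d(B,Y)^2-\tfrac14d(A,B)^2\qquad(Y\in\mathcal P).\tag{4}$$

## 4. Proof of Theorem A and its corollaries

Assume first that $c=1$, and write $\pi(g)=\pi(\delta_g)$. Replace the norm of $X$ by the equivalent norm $\sup_g\|\pi(g)x\|$. This does not change spectra. Now every $\pi(g)$ is an isometry, and $\|\pi(f)\|\le\|f\|_1$.

Consider pairs $\alpha=(S,\varepsilon)$, where $S\subseteq G$ is finite and $0<\varepsilon<1$. They are directed by increasing $S$ and decreasing $\varepsilon$. For each $\alpha$ choose:

* a nonempty finite set $F$ with $|gF\setminus F|\le\varepsilon|F|$ for $g\in S$;
* by Lemma 1, a subspace $V\subseteq X$ of finite dimension $n\geq1$ with $\dim(V/V_g)\le\varepsilon n$ for $g\in S\cup F\cup SF$;
* an inner product on $V$ as in Lemma 2.

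The operators on $V$ constructed below depend on $\alpha$. We usually suppress this index.

### Step 1. A bounded approximate orbit

For $g\in G$, define $\rho(g)\in GL(V)$ to equal $\pi(g)$ on $V_g$ and to map $V_g^\perp$ unitarily onto $(\pi(g)V_g)^\perp$. Then $\rho(e)=I$. Lemma 2, applied to $\pi(g)|_{V_g}$ and to its inverse, gives
$$\nu(\rho(g)^{\pm1},t)\le C_1t^{-1/2}\qquad(g\in G,\ t\ge1).\tag{5}$$
If $x\in V_h\cap V_{gh}$, then $\pi(h)x\in V_g$. Therefore
$$\rho(g)\rho(h)=\rho(gh)\quad\text{on }V_h\cap V_{gh}.\tag{6}$$

Let $Z$ be a product of three operators of the form $\rho(g)^{\pm1}$. By (2) and (5), $\nu(Z^{\pm1},t)\le3C_1t^{-1/6}$ for $t\ge1$. So for $r\ge0$, the proportion of indices with $|\log s_i(Z)|>r$ is at most $6C_1\exp(-r/6)$. Consequently $\frac1n\sum_i\log^4s_i(Z)$ is bounded by an absolute constant.

Let $\kappa$ be the proportion of singular values of $Z$ that differ from $1$. By (3) and Cauchy–Schwarz,
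$$d(I,Z\cdot I)\le R\,\kappa^{1/4}\tag{7}$$
for an absolute constant $R$.

Put $y_h=\rho(h)\cdot I$. By (7),
$$d(I,y_h)\le R\qquad(h\in G).$$
For $g\in S$ and $h\in F$, take $Z=\rho(gh)^{-1}\rho(g)\rho(h)$. By (6), $Z-I$ has rank at most $2\varepsilon n$. Hence $Z^*Z-I$ has rank at most $4\varepsilon n$, and (7) gives
$$d(\rho(g)\cdot y_h,\,y_{gh})\le\eta:=R(4\varepsilon)^{1/4}.\tag{8}$$

### Step 2. An almost invariant inner product

Let $b\in\mathcal P$ minimize the proper continuous function
$$\Phi(y)=\frac1{|F|}\sum_{h\in F}d(y,y_h)^2.$$
Since $\Phi(b)\le\Phi(I)\le R^2$, some $y_h$ is within distance $R$ of $b$. Thus $d(I,b)\le2R$, and $d(b,y_h)\le3R$ for all $h\in G$. Averaging (4) over $Y=y_h$, $h\in F$, and using $\Phi(b)\le\Phi(b\#y)$, we get
$$d(b,y)^2\le2\bigl(\Phi(y)-\Phi(b)\bigr)\qquad(y\in\mathcal P).$$

Take $y=\rho(g)^{-1}\cdot b$ with $g\in S$. By (8) and the choice of $F$,
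$$\Phi(y)\le\frac1{|F|}\sum_{h\in F}\bigl(d(b,y_{gh})+\eta\bigr)^2\le\Phi(b)+9R^2\varepsilon+6R\eta+\eta^2.$$
It follows that $d(b,\rho(g)\cdot b)\to0$ along the net, for each fixed $g\in G$.

Put $a=b^{1/2}$ and $\tilde\rho(g)=a^{-1}\rho(g)a$. Then $d(I,\tilde\rho(g)\cdot I)=d(b,\rho(g)\cdot b)$. By (3),
$$\frac1n\sum_i\log^2s_i(\tilde\rho(g))\longrightarrow0\qquad(g\in G).\tag{9}$$
Since $d(I,a\cdot I)\le2R$, equation (3) and Chebyshev's inequality also give
$$\nu(a^{\pm1},t)\le R^2/\log^2t\qquad(t>1).\tag{10}$$

### Step 3. The $*$-representation

Call a net of operators $T_\alpha\in B(V_\alpha)$ *tight* if $\sup_\alpha\nu(T_\alpha,t)\to0$ as $t\to\infty$. Call it *null* if $\lim_\alpha\nu(T_\alpha,t)=0$ for every $t>0$. Write $T\approx T'$ if $T-T'$ is null.

By (2), tight nets form an algebra and null nets form a vector space. The product of a tight net and a null net, in either order, is null. A net with $\operatorname{rank}(T_\alpha)/n_\alpha\to0$ is null.

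By (5) and (10), the nets $\rho(g)$, $a^{\pm1}$ and $\tilde\rho(g)$ are tight. Let $\tilde\rho(g)=u(g)|\tilde\rho(g)|$ be the polar decomposition, so that $u(g)$ is unitary. By (9), $u(g)\approx\tilde\rho(g)$. Together with (6), this yields
$$u(g)u(h)\approx\tilde\rho(g)\tilde\rho(h)\approx\tilde\rho(gh)\approx u(gh).\tag{11}$$

Let $\mathcal U$ be an ultrafilter containing all tails of the net, and write $\operatorname{tr}=\frac1n\operatorname{Tr}$. Let $M$ be the $C^*$-algebra of norm-bounded nets $(T_\alpha)$, modulo the closed ideal of those with $\lim_{\mathcal U}\operatorname{tr}(T_\alpha^*T_\alpha)=0$. Then $\tau=\lim_{\mathcal U}\operatorname{tr}$ is a faithful tracial state on $M$.

A norm-bounded null net is zero in $M$, because $\operatorname{tr}(T^*T)\le t^2+s_{\max}(T)^2\nu(T,t)$. So by (11), the classes of the nets $u(g)$ form a unitary representation of $G$ in $M$. Let $\sigma:\ell^1(G)\to M$ be its integrated form. Thus $\sigma(f)$ is the class of $u(f)=\sum_gf(g)u(g)$.

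### Step 4. Transfer of lower bounds

Let $\mu_f$ be the spectral distribution of $|\sigma(f)|$ with respect to $\tau$. Put
$$\beta(t)=C_1t^{-1/2}+2R^2/\log^2t.$$

**Claim.** *If $f\in\ell^1(G)$ and $\|\pi(f)x\|\ge\|x\|$ for all $x\in X$, then*
$$\mu_f\bigl([0,(8t^3)^{-1})\bigr)\le\beta(t)\qquad(t>1).\tag{12}$$

Fix $t>1$. Choose a finitely supported $f'$ with $\|f-f'\|_1\le(8t^3)^{-1}$. Then $\|\pi(f')x\|\ge\frac12\|x\|$ for all $x$.

Let $W=\bigcap_{g\in\operatorname{supp}f'}V_g$, so that $\dim(V/W)/n\to0$. On $W$, the operator $\rho(f')=\sum_gf'(g)\rho(g)$ agrees with $\pi(f')$. Define $L\in B(V)$ to be the inverse of $\pi(f')|_W$ on $\pi(f')W$, and zero on the orthogonal complement. Then $L\rho(f')\approx I$. By Lemma 2, $\nu(L,2s)\le C_1s^{-1/2}$ for all $s\ge1$.

Put $\tilde L=a^{-1}La$. This net is tight. By (2), (10) and the relation $u(f')\approx a^{-1}\rho(f')a$, we have
$$\nu(\tilde L,2t^3)\le\beta(t),\qquad\tilde L\,u(f')\approx I.$$
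Hence there is a subspace of $V$ of codimension at most $(\beta(t)+o(1))n$ on which
$$\tfrac12|x|\le|\tilde Lu(f')x|\le2t^3|u(f')x|.$$
The $u(g)$ are unitary, so $|u(f-f')x|\le(8t^3)^{-1}|x|$. On the same subspace we therefore have $|u(f)x|\ge(8t^3)^{-1}|x|$. Thus at most $(\beta(t)+o(1))n$ singular values of $u(f)$ are smaller than $(8t^3)^{-1}$.

For every continuous $\varphi:[0,\infty)\to[0,1]$ vanishing on $[(8t^3)^{-1},\infty)$, it follows that
$$\int\varphi\,d\mu_f=\lim_{\mathcal U}\operatorname{tr}\varphi(|u(f)|)\le\beta(t).$$
Taking the supremum over $\varphi$ proves the claim.

### Step 5. The spectral inclusion

Suppose $f=f^*$ and $\pi(f)$ is invertible. After scaling, assume $\|\pi(f)^{-1}\|\le1$. The claim applies to every power $f^k$, and $|\sigma(f^k)|=|\sigma(f)|^k$. So (12) gives
$$\mu_f\bigl([0,(8t^3)^{-1/k})\bigr)\le\beta(t).$$
Letting $k\to\infty$ and then $t\to\infty$, we obtain $\mu_f([0,1))=0$. Since $\tau$ is faithful, $|\sigma(f)|\ge1$. Hence the self-adjoint element $\sigma(f)$ is invertible.

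Applying this to $f-\zeta$ for real $\zeta$ proves $\operatorname{sp}\sigma(f)\subseteq\operatorname{sp}\pi(f)$ for all $f=f^*$. If $f$ is arbitrary and $\pi(f)=0$, then $\pi(f^*f)=0$. So $\operatorname{sp}\sigma(f^*f)=\{0\}$, and $\sigma(f)=0$. This proves Theorem A for $c=1$.

### Step 6. Cocycles

For general $c$, let $\Gamma=\{z\delta_g:z\in\mathbb T,\ g\in G\}\subseteq\ell^1(G,c)$. This is the Mackey group of [1], but we give it the discrete topology. It is a central extension of $G$, so it is amenable.

The inclusion of $\Gamma$ extends to a surjective contractive $*$-homomorphism $\chi:\ell^1(\Gamma)\to\ell^1(G,c)$. Apply the untwisted case to $\pi\circ\chi$, obtaining $\sigma'$. Since
$$\ker\chi\subseteq\ker(\pi\circ\chi)\subseteq\ker\sigma',$$
we can write $\sigma'=\sigma\circ\chi$. Every self-adjoint element has a self-adjoint lift under $\chi$, so $\sigma$ has the required properties. ∎

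**Proof of Corollary B.** Let $J$ be a proper ideal. Its closure $\overline J$ is proper because the algebra is unital. Apply Theorem A to left multiplication on $\ell^1(G,c)/\overline J$. This gives $J\subseteq\ker\sigma$.

Composing $\sigma$ with an irreducible representation of the $C^*$-algebra generated by its range proves assertion 1. If $J$ is maximal, then $J=\ker\sigma$, which proves assertion 2. If $C^*(G,c)$ is simple, then the extension of $\sigma$ to $C^*(G,c)$ is injective. Since $\ell^1(G,c)$ embeds in $C^*(G,c)$, we get $J=0$. ∎

**Proof of Corollary C.** If $G$ is amenable, its full and reduced $C^*$-algebras coincide. An element invertible on $\ell^2(G)$ is then invertible in every irreducible $*$-representation, and Corollary B applies.

If $G$ is not amenable, Kesten's criterion gives a probability measure $\mu$ on $G$ with $\|\lambda_2(\mu)\|<1$. Then $\delta_e-\mu$ is invertible on $\ell^2(G)$, but it lies in the proper ideal $\{f:\sum_gf(g)=0\}$. ∎

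## 5. Proof of Theorem D

We use two standard facts. All integrals over tori are with respect to Haar probability measure.

**(i)** If $P$ is a nonzero Laurent polynomial with integer coefficients, then $\int_{\mathbb T^d}\log|P|\ge0$. Indeed, by Jensen's formula, the integral in the last variable is at least the logarithm of the modulus of the leading coefficient. Induction on $d$ ends with a nonzero integer.

**(ii)** There is an absolute constant $C$ such that an $N\times N$ matrix $Z$ with independent entries uniform on $\mathbb T$ satisfies $\mathbb E\|Z\|\le C\sqrt N$. This follows from [18, Section 4.4], applied to the real and imaginary parts.

### The upper bound in (1)

Suppose $\operatorname{supp}f\subseteq S^n$ and $\|\lambda_2(f)\|\le1$. Then
$$\|\lambda_1(f)\|=\|f\|_1\le|S^n|^{1/2}\|f\|_2\le|S^n|^{1/2}.$$
The Riesz–Thorin theorem gives $M_q(n)\le|S^n|^{1/q-1/2}$.

### The lower bound in (1)

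Fix $j\ge1$ and $m\ge2$. Put $A=S^j$, $N=|A|$ and $\gamma=\gamma(S)$. For a matrix $Z=(z_{a,b})\in\mathbb T^{A\times A}$, define
$$h_Z=\sum_{a_1,\dots,a_m\in A}z_{a_1,a_2}z_{a_2,a_3}\cdots z_{a_{m-1},a_m}\,\delta_{a_1a_2\cdots a_m},\qquad f_Z=h_Z+h_Z^*.$$
Then $f_Z$ is self-adjoint and supported in $S^{jm}$.

*The norm on $\ell^2$ is small.* Let $H=\ell^2(G)$. Let $U$ be the diagonal unitary on $H^A$ with entries $\lambda_2(\delta_a)$. Let $J:H\to H^A$ be the diagonal embedding, which has norm $\sqrt N$. With $Z$ acting on $H^A$ as a scalar matrix,
$$\lambda_2(h_Z)=J^*U(ZU)^{m-1}J.$$
Therefore
$$\|\lambda_2(f_Z)\|\le2N\|Z\|^{m-1}.\tag{13}$$

*The spectral radius on $\ell^q$ is large on average.* Fix $k\ge1$ and put $B=S^{jmk}$, so that $|B|\ge\gamma^{jmk}$. Each coefficient $f_Z^k(g)$ of the convolution power $f_Z^k$ is a Laurent polynomial in the $z_{a,b}$ with nonnegative integer coefficients. It is nonzero when $g\in B$, because $g$ is then a product of $mk$ elements of $A$.

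By the arithmetic–geometric mean inequality,
$$\log\|\lambda_q(f_Z)^k\|\ge\log\|f_Z^k\|_q\ge\frac1q\log|B|+\frac1{|B|}\sum_{g\in B}\log|f_Z^k(g)|.$$
Integrating and using (i), we get
$$\int\frac1k\log\|\lambda_q(f_Z)^k\|\,dZ\ge\frac{jm}{q}\log\gamma.$$
Along $k=1,2,4,\dots$, the integrands are uniformly bounded above and decrease to $\log r_q(f_Z)$. Monotone convergence gives
$$\int\log r_q(f_Z)\,dZ\ge\frac{jm}q\log\gamma.\tag{14}$$

By (13), $r_q(f_Z)\le2N\|Z\|^{m-1}M_q(jm)$ for every $Z$. Take logarithms and integrate. Using (14), (ii) and concavity of the logarithm, we find
$$\log M_q(jm)\ge\frac{jm}q\log\gamma-\log(2N)-(m-1)\log(C\sqrt N).$$
The function $M_q$ is nondecreasing. Letting $m\to\infty$ therefore gives
$$\liminf_{n\to\infty}\frac1n\log M_q(n)\ge\frac1q\log\gamma-\frac1j\log\bigl(C|S^j|^{1/2}\bigr).$$
As $j\to\infty$, the right side tends to $(1/q-1/2)\log\gamma$. This proves (1).

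### The equivalences

**(a) ⇒ (b).** This is Hulanicki's argument. If $h$ is supported in $S$, then $\|h^k\|_1\le|S^k|^{1/2}\|\lambda_2(h)\|^k$. So (a) implies $r_1(h)\le\|\lambda_2(h)\|$ for all finitely supported $h$.

Let $f$ be finitely supported and invertible on $\ell^2(G)$. For small $\varepsilon>0$, both $1-\varepsilon f^*f$ and $1-\varepsilon ff^*$ have norm less than $1$ on $\ell^2(G)$. Hence $f^*f$ and $ff^*$ are invertible in $\ell^1(G)$. Thus $f$ is invertible in $\ell^1(G)$, and so on every $\ell^p(G)$.

**(b) ⇒ (c).** Apply (b) to $f-\zeta$ with $\zeta\notin\mathbb R$.

**(c) ⇒ (a).** For $f=f^*$, the spectra on $\ell^p(G)$ and on the space with the conjugate exponent are complex conjugates of each other. So we may assume $p<2$. Fix $q\in(p,2)$, and define $\theta\in(0,1)$ by $1/q=(1-\theta)/p+\theta/2$. We use the interpolation idea of [17].

Let $f=f^*$ be finitely supported with $\|\lambda_2(f)\|\le1$. By (c), there is a compact real interval $I\supseteq[-1,1]$ containing $\operatorname{sp}\lambda_p(f)$. Let $\zeta\in\operatorname{sp}\lambda_q(f)$. For every polynomial $P$, the Riesz–Thorin theorem applied to the powers of $P(f)$ gives
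$$|P(\zeta)|\le r_q(P(f))\le r_p(P(f))^{1-\theta}r_2(P(f))^\theta\le\Bigl(\sup_I|P|\Bigr)^{1-\theta}\Bigl(\sup_{[-1,1]}|P|\Bigr)^\theta.$$
In particular, $P\mapsto P(\zeta)$ extends to a character of $C(I)$, so $\zeta\in I$. By the Weierstrass theorem, the inequality between the outer terms holds for every continuous function on $I$. Taking the function $\operatorname{dist}(\cdot,[-1,1])$ shows that $\zeta\in[-1,1]$.

Thus $M_q(n)\le1$ for every $S$ and $n$. By (1), $\gamma(S)=1$ for every $S$. ∎

## 6. A non-amenable Wiener group

The following adapts to $\ell^1$ the construction of group rings with simple augmentation ideal by Bonvallet, Hartley, Passman and Smith [4].

**Proposition 3.** *There is a countable group $G$ containing the free group $F_2$ whose algebra $\ell^1(G)$ has exactly two proper closed ideals, namely $0$ and the augmentation ideal. In particular, $G$ is a non-amenable Wiener group.*

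*Proof.* Put $G_0=F_2$. Given a countable group $G_n$, let $A_n$ be the vector space over $\mathbb Z/2$ with basis $(a_g)_{g\in G_n}$. Let $H_n\le GL(A_n)$ be generated by $G_n$, acting on the basis by left translation, and by all automorphisms that fix all but finitely many basis vectors. Every countable group embeds in a countable simple group, so we can choose a countable simple group $G_{n+1}\supseteq A_n\rtimes H_n\supseteq G_n$. Then $G=\bigcup_nG_n$ is simple.

Let $J\ne0$ be a closed ideal, and choose $f\in J$ with $f(e)=1$. Choose a finite set $F\ni e$ with $\sum_{g\notin F}|f(g)|<1$, and choose $n$ with $F\subseteq G_n$. Let $A\le A_n$ be spanned by $\{a_g:g\in F\}$. For each character $\psi$ of $A$, the element
$$p_\psi=|A|^{-1}\sum_{a\in A}\psi(a)\delta_a$$
is an idempotent of norm $1$.

Let $p=p_\psi$, where $\psi(a_e)=-1$ and $\psi(a_g)=1$ for $g\in F\setminus\{e\}$. For such $g$,
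$$p\delta_gp=p\delta_{a_g}\delta_gp=p\delta_g\delta_{a_e}p=-p\delta_gp,$$
so $p\delta_gp=0$. Hence $\|pfp-p\|_1<1$. Thus $pfp$ is invertible in $p\ell^1(G)p$, and $p\in J$.

Every automorphism of $A$ is implemented by conjugation in $G$, and $GL(A)$ is transitive on nontrivial characters. So $J$ contains $p_{\psi'}$ for every nontrivial $\psi'$. It therefore contains $\delta_e-\delta_{a_e}$.

The normal subgroup $\{g:\delta_e-\delta_g\in J\}$ is thus nontrivial, and so equals $G$. Hence $J$ contains the augmentation ideal, which has codimension one. Both proper closed ideals are annihilated by the trivial representation. ∎

We do not know whether every discrete group is Wiener. The proof of Theorem A needs almost invariant subspaces, so it does not decide the case of $F_2$.
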